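\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathbb X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cc}{\mathfrak c}
\newcommand{\m}{\mathbf m}
\newcommand{\sA}{\mathsf A}
\newcommand{\sF}{\mathsf F}
\newcommand{\sN}{\mathsf N}
\newcommand{\sP}{\mathsf P}
\newcommand{\sR}{\mathsf R}
\newcommand{\sZ}{\mathsf Z}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\PConf}{PConf}
\DeclareMathOperator{\Sym}{Sym}
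\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\AS}{AS}
\allowdisplaybreaks

\begin{document}

\title[Moments of quadratic twists in short progressions]{Moments of quadratic twists of elliptic curve $L$--functions in short progressions over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate, with a power saving, all integer moments and mixed moments of quadratic twists of non-isotrivial elliptic curves over $\F_q(t)$, when the twisting polynomial is confined to a single short interval or arithmetic progression. The modulus is arbitrary, the curves may vary, and the number of twists may be as small as the $\varepsilon$-th power of the conductor. We require $q$ to be prime to $6$ and large in terms of $\varepsilon$ and the order of the moment.
\end{abstract}
\maketitle

\section{Introduction and statement of results}

Moments are the basic measure of the size of the central values in a family of $L$--functions. Their leading terms were conjectured by Keating and Snaith \cite{KS}, and complete main terms were proposed in \cite{CFKRS,DGH}. These conjectures become harder as the order of the moment grows, and also as the family becomes small compared with its conductor.

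For quadratic twists of a modular form, the second moment was evaluated by Soundararajan and Young \cite{SY} on GRH and by Li \cite{Li} unconditionally. Wei and Zhai \cite{WZ} have reduced the error term to $O(X)$, against a main term of size $X\log X$. Hoffstein and Kontorovich \cite{HK} studied the dependence on the form in order to bound the first non-vanishing twist.

Over $\F_q(t)$, Bui, Florea, Keating and Roditty-Gershon \cite{BFKR} averaged over all twists of degree $2g+1$ of a fixed elliptic curve. They found the first moment, and the leading term of the second moment, which has size $g$, with an error $O(g^{1/2+\varepsilon})$. They left open the mixed moment of two curves. For quadratic Dirichlet $L$--functions, each moment over the full family is now known when $q$ is large in terms of its order, by Bergstr\"om, Diaconu, Petersen and Westerland \cite{BDPW} and Miller, Patzt, Petersen and Randal-Williams \cite{MPPRW}. Related topological methods were applied to Selmer groups of quadratic twists by Ellenberg and Landesman \cite{EL}. In another direction, Sawin evaluated sums of divisor-like functions, for large $q$, in very short intervals \cite{Saw1} and in very short progressions to square-free moduli \cite{Saw2}.

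Here we prove the moment conjectures for twists of elliptic curves in every interval and every progression whose length is a fixed power of the conductor, however small that power is. As in the works just mentioned, $q$ is large but fixed.

We begin with the notation. Let $q$ be a power of a prime $p\ge5$. Let $E_1,\dots,E_k$ be elliptic curves over $\F_q(t)$ with non-constant $j$-invariants, any two of which are equal or else non-isogenous over $\overline\F_q(t)$. Write $i\sim j$ if $E_i=E_j$, let $k_i$ be the number of $j\sim i$, and suppose that $E_1,\dots,E_l$ are the distinct curves. Let $\mathfrak f_i$ be the degree of the conductor of $E_i$, and $M_i$ the product of its finite primes of multiplicative reduction. Let $\Delta$ be the product of the finite primes that are bad for some $E_i$.

For $D$ monic, square-free, of degree $n$ and prime to $\Delta$, put $\chi_D(f)=(\frac Df)$ and
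\begin{equation}\label{series}
\cL_i(x,D):=L(E_i\otimes\chi_D,s)=\cL_{i,\infty}(x)\sum_{f\ \mathrm{monic}}\frac{\lambda_i(f)\chi_D(f)}{\sqrt{|f|}}x^{\deg f},\qquad x=q^{1/2-s}.
\end{equation}
Here $|\lambda_i|$ is bounded by the divisor function and $\cL_{i,\infty}$ is the Euler factor at infinity. This is a polynomial of degree $N_i=2n+\mathfrak f_i+O(1)$, with $N_i\ge2n-4$, and
\begin{equation}\label{fe}
\cL_i(x,D)=\epsilon_i(D)\,x^{N_i}\cL_i(1/x,D),\qquad\epsilon_i(D)=\pm\chi_D(M_i).
\end{equation}
The sign $\pm$, the degree $N_i$ and the factor $\cL_{i,\infty}$ depend on $D$ only through $n$.

Let $D_0$ and $Q$ be coprime monic polynomials with $\deg D_0=n$, and let $1\le h\le n-\deg Q$. We set
\[
\cA=\{D_0+Qf:\deg f<h\},\qquad\cc=n+\mathfrak f_1+\dots+\mathfrak f_k,
\]
and let $\cA^*$ consist of the square-free members of $\cA$ prime to $\Delta$. Thus $|\cA|=q^h$, and $\cc$ is comparable to the degree of the conductor of $\prod_i\cL_i$. Short intervals are the case $Q=1$.

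To describe the main term, take independent random variables $\X(P)$ indexed by the primes. For $P\mid Q$ let $\X(P)=\chi_{D_0}(P)$. For the other primes let $1$ and $-1$ be equally likely, and let $0$ have probability $1/(|P|+1)$ if $P\nmid\Delta$ and probability zero if $P\mid\Delta$. Extend $\X$ completely multiplicatively, and define $\cL_i(x,\X)$ and $\epsilon_i(\X)$ by putting $\X$ in place of $\chi_D$. For $I\subset\{1,\dots,k\}$ write $\epsilon_I=\prod_{i\in I}\epsilon_i$ and
\[
Z_I(x)=\mathbb E\Big(\epsilon_I(\X)\prod_{i=1}^k\cL_i(x_i,\X)\Big),\qquad Y_I(x)=Z_I(x)\prod_{i<j,\ i\sim j}(1-x_ix_j).
\]
We shall see that $Y_I$ is holomorphic for $|x_i|\le q^{1/5}$. The recipe of \cite{CFKRS} predicts the mean value
\[
\cM(x)=\sum_IZ_I(x^I)\prod_{i\in I}x_i^{N_i},
\]
where $x^I$ is obtained from $x$ by inverting the coordinates in $I$. The poles of the individual terms cancel.

\begin{theorem}\label{main}
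There are constants $C,c>0$, depending only on $k$, such that for $|x_1|=\dots=|x_k|=1$ we have
\begin{equation}\label{mainsum}
\sum_{D\in\cA^*}\prod_{i=1}^k\cL_i(x_i,D)=|\cA^*|\,\cM(x)+O_k\big(C^{\cc}q^{C+(1-c)h}\big).
\end{equation}
Moreover, let $\varepsilon>0$ and suppose that
\begin{equation}\label{range}
q\ge q_0(k,\varepsilon),\qquad h\ge\varepsilon\cc,\qquad h\ge h_0(k).
\end{equation}
Then $\cA^*$ is non-empty and, uniformly in $D_0$, $Q$ and the curves,
\[
\frac1{|\cA^*|}\sum_{D\in\cA^*}\prod_{i=1}^kL(E_i\otimes\chi_D,\tfrac12)=\cM(1,\dots,1)+O_k\big(|\cA|^{-c/2}\big).
\]
\end{theorem}

Call $\cA$ \emph{obstructed} if no value of $\X$ makes all the $\epsilon_i(\X)$ equal to $1$. In that case the product of the central values vanishes on all of $\cA^*$. Otherwise the main term dominates.

\begin{theorem}\label{leading}
Assume \eqref{range}, and that $\cA$ is not obstructed. Then
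\[
\frac1{|\cA^*|}\sum_{D\in\cA^*}\prod_{i=1}^lL(E_i\otimes\chi_D,\tfrac12)^{k_i}=\big(1+O(\cc^{-1/5})\big)\,\mathfrak a\prod_{i=1}^l\gamma_{k_i}N_i^{k_i(k_i-1)/2},
\]
where $\gamma_r=\prod_{0\le i<j<r}(i+j)^{-1}$ and $\mathfrak a=\sum_{I\subset\{1,\dots,l\}}Y_I(1,\dots,1)$. We have $\mathfrak a>0$ and $|\log\mathfrak a|\ll\cc^{4/5}$. The implied constants depend only on $k$, $\varepsilon$ and $q$.
\end{theorem}

The second moment of \cite{BFKR}, and the mixed moment asked for there, are the case $k=2$, $Q=1$, $h=n$ with the curves fixed. We do not remove the condition on $q$. For small $q$ the estimate \eqref{mainsum} is trivial, whereas \cite{BFKR} allows every $q\equiv1\pmod4$ prime to $6$. We have also made no attempt to compute $C$ and $c$.

Comparing two moments gives simultaneous non-vanishing in the same range.

\begin{corollary}\label{cor}
Fix $k$, $\varepsilon$, and $q$ sufficiently large in terms of them. If $h\ge\varepsilon\cc$ and $\cA$ is not obstructed, then as $h\to\infty$,
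\[
\#\big\{D\in\cA^*:L(E_i\otimes\chi_D,\tfrac12)\ne0\text{ for }1\le i\le k\big\}\ge|\cA|\exp\big(-O(h^{4/5})\big).
\]
\end{corollary}

\section{Some useful lemmas}

From now on $C$ and $c$ denote large and small positive constants that depend only on $k$ and may change from line to line. Cohomology and fundamental groups are geometric. We use $2$-adic sheaves, because quadratic characters become trivial modulo $2$, and we identify $\overline{\mathbb Q}_2$ with $\C$. The Artin--Schreier sheaf of a function $F$ is written $\AS(F)$.

Let $T$ consist of $\infty$ and the roots of $Q\Delta$, and put $U=\PP^1\setminus T$. Let $X=\Conf_n(U)$ be the variety of monic square-free polynomials of degree $n$ with roots in $U$, and let $\PConf_n(U)$ be its cover obtained by ordering the roots. A rank one sheaf $\psi$ on $U$ gives one on $X$, still called $\psi$, with stalks $\bigotimes_{D(y)=0}\psi_y$.

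The rank two sheaves $\cF_i=H^1(E_i)$ are tame, as $p\ge5$. They are irreducible with geometrically trivial determinant, and $\cF_1,\dots,\cF_l$ are pairwise non-isomorphic by the isogeny theorem. In particular $\deg\Delta\ge2$. The spaces
\[
V_i(D)=H^1\big(\PP^1,j_*(\cF_i\otimes\chi_D)\big)(1)
\]
form a lisse orthogonal sheaf $V_i$ on $X$, pure of weight $0$, and $\cL_i(x,D)=\det(1-x\,\mathrm{Fr}_D\mid V_i)$; see \cite{KatzT}. Put
\[
\cS=\bigotimes_{i=1}^k\wedge^*V_i=\bigoplus_\m\cS_\m,\qquad\cS_\m=\bigotimes_{i=1}^k\wedge^{m_i}V_i.
\]
Let $\widetilde U\to U$ be the smallest connected cover, over $\overline\F_q$, that trivialises every $E_i[2]$. Its Galois group $\Gamma$ has order dividing $6^k$. The preimage $\widetilde X$ of $X$ in $\widetilde U^n$ is Galois over $X$ with group $\Gamma\wr S_n$.

The first lemma is due to Getzler \cite{Get}; see Petersen \cite{Pet} for general sheaves. It also holds for a punctured Riemann sphere.

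\begin{lemma}\label{blocks}
Let $\cG_1,\dots,\cG_n$ be local systems of vector spaces on $U$. There is a spectral sequence, compatible with permutations, converging to $H_c^*(\PConf_n(U),\boxtimes\,\cG_i)$. Its first page is the sum, over the partitions of $\{1,\dots,n\}$ into blocks $B$, of
\[
\bigotimes_BH_c^*\Big(U,\bigotimes_{i\in B}\cG_i\Big)^{\oplus(|B|-1)!}[1-|B|].
\]
Thus a block contributes in degree $|B|$, and in degree $|B|+1$ only if $\bigotimes_{i\in B}\cG_i$ has coinvariants.
\end{lemma}

\begin{lemma}\label{katz}
If $Z\subset\mathbb A^M$ is defined by $r$ equations of degree at most $3$, then $\sum_i\dim H^i_c(Z,\F_2)\le C^{M+r}$.
\end{lemma}

\begin{proof}
We repeat Katz's argument \cite{KatzB} with coefficients $\overline\F_2$. If the equations are $F_j=0$, then $H_c^i(Z)=H_c^{i+2r}(\mathbb A^{M+r},\AS(\sum y_jF_j))$. Let $b_s$ be the supremum of the total Betti number of $\AS(F)$ on $\mathbb A^s$ for $\deg F\le4$. The Euler characteristic is that of the $2$-adic sheaf, so it is at most $3\cdot6^s$ in absolute value \cite[Theorem 12]{KatzB}. The groups $H_c^i$ vanish for $i<s$. For $i>s$ they are quotients of $H_c^{i-2}$ of a general hyperplane, by the affine weak Lefschetz theorem, which holds with finite coefficients (see \cite[Lemma 3.3]{Bei}). Hence $b_s\le3\cdot6^s+2b_{s-1}$.
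\end{proof}

\begin{lemma}\label{mod2}
\textup{(a)} Every composition factor of the reduction of $\cS$ modulo $2$ is a representation of $\Gamma\wr S_n$.

\textup{(b)} Let $Z$ be the intersection of $X$ with an affine subspace of the space of monic polynomials of degree $n$, and let $\theta$ be a rank one sheaf of order at most $2$ on $X$. Then $\sum_i\dim H_c^i(Z,\cS\otimes\theta)\le C^\cc$.
\end{lemma}

\begin{proof}
Let $\cW_i$ be the lisse sheaf with stalks $H^1(\mathbb A^1,j_!(\cF_i\otimes\chi_D))$, formed with $\mathbb Z_2$-coefficients, where $j$ is the inclusion of $\{D\Delta\ne0\}$. The groups $H^0$ and $H^2$ vanish even modulo $2$. So $\cW_i$ is torsion-free and there is an exact sequence
\begin{equation}\label{exact}
0\to\bigoplus_{D(y)=0}E_i[2]_y\to\cW_i/2\to(\text{a constant sheaf of rank }O(\cc))\to0.
\end{equation}
After inverting $2$, the inertia invariants at the roots of $\Delta$ form a subsheaf $\mathcal N_i\subset\cW_i$, which is a sum of $O(\cc)$ characters of order at most $2$. The sheaf $V_i$ is contained in $\cW_i/\mathcal N_i$, with a constant quotient $\mathcal N_i'$ of rank at most $2$ coming from infinity.

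By \eqref{exact}, $\pi_1(\widetilde X)$ acts on $\cW_i$, and hence on $\cS$, through a pro-$2$ group. A normal pro-$2$ subgroup acts trivially on an irreducible representation in characteristic $2$. This proves (a).

Koszul complexes resolve $\wedge^mV_i$ by the sheaves $\wedge^{m-j}(\cW_i/\mathcal N_i)\otimes\Sym^j\mathcal N_i'$, and $\wedge^m(\cW_i/\mathcal N_i)$ by the sheaves $\wedge^{m-j}\cW_i\otimes\Sym^j\mathcal N_i$. The symmetric powers are sums of at most $C^\cc$ characters that are trivial modulo $2$. Reducing modulo $2$ and using \eqref{exact}, it therefore suffices to bound the Betti numbers of the $\F_2$-sheaf $\bigotimes_{D(y)=0}\bigotimes_i\wedge^*E_i[2]_y$ on $Z$. As a $\mathrm{GL}_2(\F_2)$-module, $\wedge^*\F_2^2$ is the permutation module on $\F_2^2$. So we need the $\F_2$-Betti numbers of the cover of $Z$ that parametrises a section of each $E_i[2]$ over the roots of $D$.

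After an isogeny we may assume that $j(E_i)$ is not a $p$-th power. By Szpiro's inequality \cite{PS} the minimal discriminant then has degree at most $6\mathfrak f_i$. Hence the coefficients $A_i,B_i\in\F_q[t]$ of a minimal short Weierstrass model have degree $O(\cc)$. The cover is given by the congruences
\[
D'\Delta u\equiv1,\qquad e_i^2\equiv e_i,\qquad e_iy_i\equiv y_i,\qquad y_i^3+A_iy_i+e_iB_i\equiv0\pmod D
\]
in polynomials $u,e_i,y_i$ of degree less than $n$. Taking the quotients by $D$ as further unknowns, we obtain $O(k\cc)$ equations of degree at most $3$ in $O(k\cc)$ variables. Now apply Lemma \ref{katz}.
\end{proof}

\begin{lemma}\label{order}
Let $\psi$ be a rank one sheaf on $U$ whose order is finite and divisible by an integer $r$ prime to $6$. Then $H_c^i(X,\cS\otimes\psi)=0$ for $i>n+n/r$. With the other data fixed, these groups have bounded dimension as $\psi$ varies with bounded Swan conductors.
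\end{lemma}

\begin{proof}
Reduce modulo $2$, and resolve each composition factor of $\cS$ on the left by free $\overline\F_2[\Gamma\wr S_n]$-modules. Both assertions then follow from the same assertions for
\[
H_c^*(\widetilde X,\overline\psi)=H_c^*(\PConf_n(U),\cG^{\boxtimes n}),\qquad\cG=\overline\F_2[\Gamma]\otimes\overline\psi.
\]
Reduction preserves the odd part of the order of $\psi$, so $\cG^{\otimes b}$ has coinvariants only if $r\mid b$. We conclude by Lemma \ref{blocks} and the Euler--Poincar\'e formula.
\end{proof}

\begin{lemma}\label{orth}
Let $J$ be a smooth, geometrically connected variety over $\F_q$. Let $t_e$ be the trace function on $J(\F_{q^e})$ of an integer combination of lisse sheaves pure of weight $w$. Suppose that the mean square of $t_e$ is $o(q^{ew})$ as $e\to\infty$ with $e\equiv1\pmod{e_0}$. Then, for some multiple $e_1$ of $e_0$, we have $t_e=0$ for all $e\equiv1\pmod{e_1}$.
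\end{lemma}

\begin{proof}
We may take $w=0$. An arithmetically irreducible sheaf that is not geometrically irreducible is induced from a constant field extension, and has trace zero when $e$ is prime to the degree of that extension. So for $e\equiv1\pmod{e_1}$ we can write $t_e=\sum_ic_i(e)t_{i,e}$. Here the $t_{i,e}$ come from geometrically irreducible and distinct sheaves, and $c_i(e)$ is a finite sum $\sum\pm\alpha^e$ with $|\alpha|=1$. By Deligne's theorem \cite{WeilII} the $t_{i,e}$ are asymptotically orthonormal, so $c_i(e)\to0$. An almost periodic sequence that tends to zero vanishes identically.
\end{proof}

\subsection{Outline of the proof}
In Section \ref{S3} we replace the progression by a complete sum. We show that the high cohomology of a progression is locally constant in the residue class, and then identify it by computing a variance. The use of vanishing cycles in the family of all residue classes comes from Sawin \cite{Saw2}; for a general modulus one must also deal with wild ramification at the boundary.

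In Section \ref{S4} we show that, after multiplication by a Weyl denominator, only the coefficients near the ends of the $L$--polynomials matter in a complete sum. The reduction to homological vanishing through Howe duality follows \cite{BDPW,MPPRW}. The vanishing theorem needed here has to be uniform in the punctures and the local systems. In Section \ref{S5} the surviving coefficients are evaluated by Weil's bound.

\section{Main proposition}\label{S3}

Consider the divisor $\mathfrak m=\operatorname{div}_0(Q)+(n-\deg Q-h+1)\infty$, of degree $n-h+1$. We regard $D$ as a section of $\mathcal O(n)$. Let $J$ be the variety of trivialisations of $\mathcal O(n)|_{\mathfrak m}$ up to scalars. Trivialising by $1$ at the finite points and by $t^n$ at infinity identifies $J$ with the generalised Jacobian of $\mathfrak m$, a group of dimension $n-h$. Restriction gives a map $\pi:X\to J$, and $\cA^*$ is the set of $\F_q$-points of one fibre. For a function $t$ on $X(\F_q)$ put
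\[
\langle t\rangle=\frac1{|J(\F_q)|}\sum_{\substack{G\mid Q\\G\text{ square-free}}}\chi_{D_0}(G)\sum_{D\in X(\F_q)}\chi_D(G)\,t(D).
\]
This is the contribution to $\sum_{D\in\cA^*}t(D)$ of the characters of $J(\F_q)$ of order at most $2$.

\begin{proposition}\label{prop}
If $t$ is the trace function of some $\cS_\m$, then
\[
\sum_{D\in\cA^*}t(D)=\langle t\rangle+O\big(C^\cc q^{C+(1-c)h}\big).
\]
\end{proposition}

\subsection{Varying the residue class}
In this subsection we work over $\overline\F_q$.

\begin{lemma}\label{lisse}
The sheaves $R^i\pi_!\cS$ are lisse on $J$ for $i>15h/8+2$.
\end{lemma}

Let $\overline X\subset\PP^n\times J$ consist of the pairs $(D,a)$ for which $D|_{\mathfrak m}$ is a multiple of $a$, possibly zero. It is a $\PP^h$-bundle over $J$, and there is an open immersion $j:X\to\overline X$. The \emph{boundary} of a fibre is the hyperplane $D|_{\mathfrak m}=0$. Let $\mathcal B$ be the complement of the largest open set on which $j_!\cG$ is universally locally acyclic over $J$ for every $\overline\F_2$-representation $\cG$ of $\Gamma\wr S_n$.

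\begin{lemma}\label{boundary}
Let $\mathcal Y$ be an irreducible closed subvariety of codimension $\kappa\le h/8-1$ in the boundary of a fibre. Then $\mathcal Y\not\subset\mathcal B$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lisse}]
The boundary is a hyperplane, so by Lemma \ref{boundary} the fibres of $\mathcal B$ have dimension at most $7h/8+1$. Pull back to a strictly henselian trait mapping to $J$. By Lemma \ref{mod2}(a), the vanishing cycles of $j_!\cS[h]$ are supported on $\mathcal B$. They lie in perverse degrees $\le0$ \cite[\S4.4]{BBD}, so they have no hypercohomology above degree $7h/8+1$. Since $\overline X\to J$ is proper, all specialisation maps of $R^i\pi_!\cS$ are isomorphisms for $i>15h/8+2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{boundary}]
Change the coordinate $t$ so that $\infty$ is neither in $T$ nor a root of the general member of $\mathcal Y$. Let $R=\prod_z(t-z)^{m_z}$ define $\mathfrak m$. After the smooth base change to $J'=(\overline\F_q[t]/R)^\times$, a chart of $\overline X$ becomes
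\[
\mathcal X=\{(\lambda,a,D):a\in J',\ D\text{ monic of degree }n,\ D\equiv\lambda a\bmod R\}.
\]
On the boundary $\lambda=0$ and $D=Rf$ with $\deg f=h-1$. Let $w=(0,a,Rf)$ be a general point of $\mathcal Y$. For each root $z$ of $R$ put
\[
r_z=\min\Big(m_z,\ \operatorname{ord}_z\Big((t-z)\Big(\frac{D'}D-\frac{a'}a\Big)\Big)\Big).
\]
This is independent of the lift of $a$, and $r_z\ge1$ exactly when $p\mid\operatorname{ord}_zD$. Let $T_0$ be the set of $z$ with $r_z=1$ and $f(z)\ne0$; for these, $p\mid m_z$. Put $R_1=\prod_{z\notin T_0}(t-z)^{r_z}$. Finally let $f_1=\prod_{i=1}^\rho(t-y_i)$ collect the simple roots of $f$ outside $T$.

\medskip\noindent\emph{Step 1: we have $\rho\ge h-1-2\kappa$ and $\deg R_1\le3\kappa$.}
The polynomial $f$ has at least $\dim\mathcal Y=h-1-\kappa$ distinct roots outside $T$. This gives the first inequality, and shows that $f$ has at most $\kappa$ roots in $T$. So at most $\kappa$ points $z\notin T_0$ have $r_z=1$.

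Keep $f/f_1$ fixed. Inside $\mathcal Y$ the point $(y_1,\dots,y_\rho)$ still moves in a variety of dimension at least $\rho-\kappa$, on which $\sum_i1/(t-y_i)$ is constant modulo $(t-z)^{r_z-1}$ whenever $r_z\ge2$. For a tangent vector $(\xi_i)$ put $g=\sum_i\xi_i/(t-y_i)$. Then $g'\equiv0\bmod(t-z)^{r_z-1}$, so the Taylor coefficients of $g$ at $z$ whose order is less than $r_z$ and prime to $p$ vanish. On the space of all such $g$, initial segments of Taylor coefficients of total length at most $\rho$ are independent. In a segment of length at least $2$, at least half of the orders are prime to $p$. If $\sum_{r_z\ge2}r_z>2\kappa$, we could choose such segments of total length $2\kappa+1$ or $2\kappa+2$, and obtain more than $\kappa$ independent conditions. This is impossible, so $\deg R_1\le3\kappa$.

\medskip\noindent\emph{Step 2: local automorphisms.}
Let $v$ range over the polynomials of large bounded degree that vanish on $T$, and put $\phi(t)=t+v(t)$. For $D=\prod(t-x_i)$ let $D_v=\prod(t-\phi(x_i))$. Then
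\[
D_v(\phi(t))=D(t)u(t),\qquad u(t)=\prod_i\frac{\phi(t)-\phi(x_i)}{t-x_i}.
\]
For $v$ near $0$, substituting $\phi$ is an automorphism of $\overline\F_q[t]/R$. Define $a_v$ by $a_v(\phi(t))\equiv a(t)u(t)\bmod R$. Then $(\lambda,a_v,D_v)\in\mathcal X$.

On an \'etale neighbourhood of $w$, Hensel's lemma gives a factorisation
\[
D=D^\flat\prod_{z\in T_0}D_z,\qquad D_z=(t-z)^{m_z}+\lambda b_z,\qquad b_z\equiv a\,(D/D_z)^{-1}\bmod(t-z)^{m_z},
\]
with $\deg b_z<m_z$. We may replace $b_z$ by $(1+\beta_z)b_z$. Correspondingly we multiply $a$ by $1+\beta_z$ at $z$, and at the other roots of $R$ by the ratio of the new $D_z$ to the old one. This ratio is $1$ when $\lambda=0$.

Composing the two operations gives a map $\Phi:\mathcal T\times\mathcal X\to\mathcal X$, defined \'etale locally at $(0,w)$, where $\mathcal T$ is the space of parameters $(v,\beta)$. It preserves $\lambda$, and it is smooth because $\Phi(0,\cdot)$ is the identity. The derivative of $\Phi(\cdot,w)$ at $0$ is
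\[
\delta\log f=-\sum_i\frac{v(x_i)}{t-x_i},\qquad\delta\log a=\delta\log f+v\Big(\frac{D'}D-\frac{a'}a\Big)+\sum_{z\in T_0}\beta_z\mathbf 1_z,
\]
where $\mathbf 1_z$ is the idempotent at $z$. Taking $v$ to vanish at all the roots of $D$, we obtain $(\delta\log a,\delta\log f)=(\xi,0)$ for every $\xi$ divisible by $R_1$. Taking $v$ divisible by $R^2$, we obtain $(g,g)$ for every $g=g_1/f_1$ with $\deg g_1<\rho$. Step 1 gives $\rho-\deg R_1>\kappa$. Therefore $\delta\log a$ takes all values, and we obtain the vectors
\begin{equation}\label{vectors}
(\delta\log a,\delta\log f)=(0,\,R_1g_0/f_1),\qquad\deg g_0\le\kappa.
\end{equation}

Over the strict henselisation at $(0,w)$, the map $\phi$ is an isomorphism from the zero scheme of $D$ to that of $D_v$, and for $z\in T$ it multiplies $t-z$ by a unit on that scheme. Such a unit has roots of every order prime to $p$. The cover $\widetilde U\to U$ is tame, so it is locally a union of Kummer covers, and $\phi$ therefore lifts to it. Also, $D_z$ is square-free and non-zero at $z$ exactly where $\lambda\ne0$. Consequently $\Phi$ preserves the open set $X$ near $(0,w)$, and
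\begin{equation}\label{invariant}
\Phi^*j_!\cG_0\cong\mathrm{pr}_{\mathcal X}^*\,j_!\cG_0
\end{equation}
for every sheaf $\cG_0$ attached to the $\Gamma\wr S_{\deg D^\flat}$-cover defined by $D^\flat$.

\medskip\noindent\emph{Step 3: the factors $D_z$.}
Fix $z\in T_0$ and translate it to $0$. Write $m_z=eq'$, with $q'$ a power of $p$ and $p\nmid e$, and write $b_z=b_0+b_1t+\cdots$. Since $r_z=1$, both $b_0$ and $b_1$ are units. Put
\[
\alpha_z=\frac1{e(q'-1)},\qquad c_z=b_0^{-1}(b_0/b_1)^{m_z}.
\]
Let $\mathcal X'\to\mathcal X$ be obtained by adjoining a root of $\lambda$ of sufficiently divisible order prime to $p$, and work over the strict henselisation of $\mathcal X'$ at $w$. The zero scheme of $D_z$ splits into $e$ pieces of degree $q'$, namely
\[
t^{q'}=\nu\big(1+u_1t+O(t^2)\big),\qquad\nu^e=-\lambda b_0,\quad u_1=b_1/(eb_0).
\]
Substitute $t=\omega y$, where $\omega^{q'-1}=\nu u_1$. The equation becomes
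\[
y^{q'}-y=\frac1{u_1\omega}+O\Big(\frac{t^2}\omega\Big).
\]
Since $2/q'>1/(q'-1)$, the last term lies in the maximal ideal of the normalisation, and Hensel's lemma removes it. The equation $y^{q'}-y=1/(u_1\omega)$ is irreducible, as its right side has a pole of order prime to $p$. It therefore defines the same field extension as $t$. Here $1/(u_1\omega)$ is a constant times $(c_z/\lambda)^{\alpha_z}$. Moreover $t^{q'}$, and hence $t$, is a $|\Gamma|$-th power in this extension, so the cover $\widetilde U$ splits at this root.

Thus the monodromy attached to $D_z$ is an elementary abelian $p$-group. It follows that on $\mathcal X'$, near $w$, every $\cG$ is a direct sum of sheaves
\begin{equation}\label{summand}
\cG_0\otimes\AS\Big(\sum_{z\in T_0}\theta_z(c_z/\lambda)^{\alpha_z}\Big),
\end{equation}
with $\cG_0$ as in \eqref{invariant} and with constants $\theta_z$ in a finite set independent of $w$. It suffices to prove local acyclicity for their extensions by zero. Indeed, $j_!\cG$ has a right resolution by sums of copies of the direct image of its pullback to $\mathcal X'$.

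\medskip\noindent\emph{Step 4: conclusion.}
Suppose that some $\theta_z$ is non-zero. Let $\alpha$ be the largest $\alpha_z$ with $\theta_z\ne0$, and let $T_1$ be the set of those $z$ for which $\theta_z\neq0$ and $\alpha_z=\alpha$. The argument of $\AS$ in \eqref{summand} is $F/\lambda^\alpha$ with $F$ regular. We claim that
\[
(a\circ\Phi,\ F\circ\Phi,\ \mathrm{pr}):\mathcal T\times\mathcal X'\to J'\times\mathbb A^1\times\mathcal X'
\]
is smooth at $(0,w)$. Granting this, \eqref{invariant} shows that the pullback of \eqref{summand} under $\Phi$ comes from $\mathbb A^1\times\mathcal X'$. Every sheaf is universally locally acyclic over a field \cite[Th.\ finitude, 2.16]{SGA}, and local acyclicity is local for the smooth topology on the source. Hence \eqref{summand} is universally locally acyclic over $J'$ near $w$. If all $\theta_z$ vanish, the same argument works without $F$, and smoothness follows from Step 2.

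It remains to find a vector \eqref{vectors} with $\delta F\ne0$. On the boundary, with $a$ fixed, $c_z$ is a constant times $f(z)^{m_z+1}/\ell_z(f)^{m_z}$, where $\ell_z(f)=f'(z)+\vartheta_zf(z)$ for a constant $\vartheta_z$. Since $p\mid m_z$, we have $\delta\log c_z=\delta\log f(z)$. So
\[
\delta F=\sum_{z\in T_1}\eta_z\,g_0(z),\qquad\eta_z=\frac{\alpha\,\theta_z\,c_z^\alpha\,R_1(z)}{f_1(z)}\ne0.
\]
As $w$ is general, it suffices to choose $g_0$ so that this algebraic function on $\mathcal Y$ is not identically zero. If $|T_1|\le\kappa+1$, let $g_0$ vanish at all but one point of $T_1$.

Otherwise, note that the linear forms $f(z),\ell_z(f)$ at any $\kappa+2$ points are independent. Cutting $\mathcal Y$ by $\kappa+1$ of the hyperplanes $\ell_z=0$ leaves codimension at most $2\kappa+1$. The forms $f(z)$ at those $\kappa+1$ points therefore cannot all vanish on the intersection. So for some $z_1\in T_1$ there is a component $\mathcal Y_1$ of $\mathcal Y\cap\{\ell_{z_1}=0\}$ on which $f(z_1)$ is not identically zero. It has codimension $\kappa+1$, so $f(z)\ell_z(f)$ vanishes identically on it for at most $\kappa+1$ points $z\in T_1$.

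Take a valuation centred at the generic point of $\mathcal Y_1$, and rescale $f$ and $f_1$ to be primitive. This multiplies all the $\eta_z$ by one factor. By Gauss's lemma, $f_1(z)$ is a unit whenever $f(z)$ is. Hence $\eta_{z_1}$ has a pole, while all but at most $\kappa$ of the other $\eta_z$ are units. Let $g_0$ vanish exactly at these exceptions. Then $\delta F$ has a pole, and so is non-zero.
\end{proof}

\subsection{The variance}
\begin{proof}[Proof of Proposition \ref{prop}]
We extend the constant field to $\F_{\mathsf q}$, where $\mathsf q=q^e$ and $e\equiv1$ modulo $\max(n,p)!$. Until the last paragraph, implied constants may depend on everything except $e$. For a character $\psi$ of $J(\F_{\mathsf q})$ and $a\in J(\F_{\mathsf q})$, put
\[
S(\psi)=\sum_{D\in X(\F_{\mathsf q})}\psi(\pi(D))\,t(D),\qquad t_e(a)=|J(\F_{\mathsf q})|\sum_{\pi(D)=a}t(D)-\sum_{\psi^2=1}\psi(a)S(\psi).
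\]
The mean square of $t_e$ is $\sum_{\psi^2\ne1}|S(\psi)|^2$. By class field theory, $\psi\circ\pi$ is the trace function of a rank one sheaf coming from $U$, with the same order as $\psi$ and with conductor at most $\mathfrak m$. We apply Deligne's bound in three cases.

If the order of $\psi$ has a prime factor larger than $\max(n,p)$, then $|S(\psi)|^2\ll\mathsf q^n$ by Lemma \ref{order}. These characters contribute $O(\mathsf q^{2n-h})$.

The group $J$ is the product of a torus and a unipotent group. For a prime $\ell\le\max(n,p)$, the order of the $\ell$-part of the group of points of the torus does not depend on our $e$. So the remaining characters have $O(1)$ restrictions to the torus. Suppose that the $p$-part of the order of $\psi$ is $r>1$. A principal unit $1+y$ modulo $(t-z)^{m_z}$ is killed by $r$ exactly when $\operatorname{ord}_zy\ge m_z/r$. Hence there are $O(\mathsf q^{(n-h+1)(1-1/r)})$ such characters. Each has $|S(\psi)|^2\ll\mathsf q^{n+n/r}$ by Lemma \ref{order}, so together they contribute $O(\mathsf q^{2n-4(h-1)/5})$.

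There remain $O(1)$ tame characters with $\psi^2\ne1$. Proposition \ref{twisted}(a) below gives $|S(\psi)|^2\ll\mathsf q^{(2-c)n+C}$ for these. Altogether the mean square of $t_e$ is $O(\mathsf q^{w_0})$, where $w_0=2n-ch+C$. We may assume that $w_0\ge2n-h/8+2$.

Now $t_e$ is the trace function of
\[
[R\Gamma_c(J)\otimes R\pi_!\cS_\m]-[R\pi'_!\cS_\m],\qquad\pi':X\times J\to J,\quad(D,b)\mapsto\pi(D)b^{-2}.
\]
The second complex becomes constant under the squaring isogeny, so its cohomology sheaves are lisse. By Lemma \ref{lisse}, the non-lisse terms of the first have weights at most $w_0$. A lisse mixed sheaf is filtered by pure lisse sheaves \cite{WeilII}. Thus for each $w>w_0$ the part of weight $w$ is an integer combination of lisse sheaves. Applying Lemma \ref{orth} from the top weight downwards, each of these parts has trace zero on $J(\F_q)$.

Hence $t_1(a)$ is a signed sum of eigenvalues of size at most $q^{w_0/2}$. There are at most $C^\cc$ of them by Lemma \ref{mod2}(b), since the total Betti number of $J$ is at most $2^n$ and a fibre of $\pi'$ is a $J[2]$-torsor over $X$. Dividing by $|J(\F_q)|\ge(q/2)^{n-h}$ completes the proof.
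\end{proof}

\section{Upper bounds for complete sums}\label{S4}

Put $N_i'=N_i+2k_i-2$, and define coefficients $c_D(\m)$, for $0\le m_i\le N_i'$, by
\[
\Pi(x)\prod_{i=1}^k\cL_i(x_i,D)=\sum_\m c_D(\m)x^\m,\qquad\Pi(x)=\prod_{i<j,\ i\sim j}(x_i-x_j)(1-x_ix_j).
\]
Let $\dist(\m)=\sum_i\min(m_i,N_i'-m_i)$.

\begin{proposition}\label{twisted}
\textup{(a)} If $\psi$ is a tame rank one sheaf of finite order on $U$ and $\psi^2\ne1$, then $H_c^i(X,\cS\otimes\psi)=0$ for $i>(2-c)n+C$.

\textup{(b)} If $G\mid Q$ and $\dist(\m)>n/2$, then $\sum_{D\in X(\F_q)}\chi_D(G)c_D(\m)\ll C^\cc q^{C+(1-c)n}$.
\end{proposition}

We recall two cases of skew Howe duality \cite{Howe}. First, $\cS=\bigotimes_{i\le l}\wedge^*(V_i\otimes\C^{k_i})$ carries an action of $\mathfrak g=\bigoplus_{i\le l}\mathfrak{so}_{2k_i}$ that commutes with $\prod O(V_i)$. The summand $\cS_\m$ has weight $(m_i-N_i/2)_i$, and orthogonal sums of the $V_i$ give tensor products of $\mathfrak g$-modules. Write $\|\mu\|=\sum|\mu_i|$, and call
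\[
\tfrac12(N_1+\dots+N_k)-\|\mu\|
\]
the \emph{defect} of an irreducible $\mathfrak g$-constituent with highest weight $\mu$. Its multiplicity space is, up to determinant twists, the irreducible representation $V_\lambda$ of $\prod O(V_i)$ attached to an $l$-tuple of partitions $\lambda$, and $|\lambda|$ equals the defect.

Second, let $H$ be symplectic of dimension $2g$ and let $F$ be a vector space. Then $\wedge^*(H\otimes F)^{\mathrm{Sp}(H)}$ is the irreducible $\mathfrak{sp}(F\oplus F^*)$-module of sections of $\mathcal O(g)$ on the Lagrangian Grassmannian of $F\oplus F^*$.

\begin{theorem}\label{vanishing}
Let $U\subset\C$ be the complement of a finite set. Let $\cF_1,\dots,\cF_l$ be pairwise non-isomorphic irreducible $\mathrm{SL}_2$-local systems on $U$, let $\psi$ have rank one, and define $\cS$ as above. Suppose that $n>C(d+1)$. Then every constituent of $H_d(\Conf_n(U),\cS\otimes\psi)$ has defect at most $C(d+1)$, and this group vanishes unless $\psi^2=1$. The constant $C$ depends only on $k$.
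\end{theorem}

\begin{proof}[Proof of Proposition \ref{twisted}]
Lift $T$ to the Witt vectors of $\overline\F_q$. By Grothendieck's specialisation theorem the tame sheaves $\cF_i$ and $\psi$ lift, with the same monodromy groups. So $\cS$ lifts, together with its $\mathfrak g$-action. The space $\PConf_n(U)$ is the complement of a relative normal crossings divisor in a fibre of $\overline{M}_{0,n+|T|}\to\overline M_{0,|T|}$, and the lifted sheaves are tame along that divisor by Abhyankar's lemma. Compactly supported cohomology is therefore the same on both fibres \cite[Exp.\ XIII]{SGA7}. Taking $S_n$-invariants and using Poincar\'e duality, $H_c^{2n-d}(X,\cS\otimes\psi)$ is the $\mathfrak g$-module of Theorem \ref{vanishing}. This gives (a).

For (b), apply the trace formula. Frobenius commutes with $\mathfrak g$, and $\Pi$ is the Weyl denominator up to a signed monomial. So a constituent of highest weight $\mu$ contributes only to those $\m$ for which $(m_i-N_i'/2)_i$ is Weyl conjugate to $\mu$ plus half the sum of the positive roots. Its defect is then $\dist(\m)+O_k(1)$, so it occurs only for $d\ge cn-C$. We conclude by Deligne's bound and Lemma \ref{mod2}(b).
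\end{proof}

The rest of this section proves Theorem \ref{vanishing}. We use the ring of components as in \cite{EVW}, and bar complexes as in \cite{RW}.

\subsection{Adding pairs of points}
Marking one root gives a finite cover of $\Conf_n(U)$, which fibres over $U$. By transfer and the Serre spectral sequence it suffices to treat a fibre, so we may freeze one root. Move it to $\infty$ by a M\"obius transformation, and normalise $\chi_D$ in the new coordinate. This may twist all the $\cF_i$ by one quadratic character, and the odd part of $\cS$ by another, which we absorb into $\psi$. After renaming, we may therefore assume that
\[
U=\C\setminus T,\qquad T\subset(-\tfrac12,0),\qquad\cF_i\otimes\chi_D\text{ has monodromy }-1\text{ at }\infty.
\]
The position of $T$ is arranged by a homeomorphism. We let $n=n_0+2g$ vary, with $n_0\in\{0,1\}$ fixed.

Let $G_n$ be the fundamental group of $\Conf_n(U)$ at $\{1,\dots,n\}$, and let $B_n$ be the braid group. Adding strands on the right gives $G_n\times B_{2g}\to G_{n+2g}$. We trivialise $\chi_D$ far out on the negative real axis, and let $F_i$ be the fibre of $\cF_i$ there. Let $\mathbb H_g$ be $H^1$ of the double cover branched at $0,1,\dots,2g,\infty$, with $B_{2g}$ moving the points $1,\dots,2g$. The local system $\cF_i\otimes\chi_D$ has no cohomology on the circle $|t|=n+\frac12$. So Mayer--Vietoris gives equivariant and associative decompositions
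\[
V_i(n+2g)=V_i(n)\perp(\mathbb H_g\otimes F_i),\qquad\mathbb H_{g+g'}=\mathbb H_g\perp\mathbb H_{g'}.
\]
Put $F=\bigoplus_{i\le l}F_i\otimes\C^{k_i}$ and $\cS(\mathbb H)=\wedge^*(\mathbb H\otimes F)$. With normalised group chains and the shuffle product,
\[
\sA=\bigoplus_{g\ge0}C_*(B_{2g},\cS(\mathbb H_g)),\qquad\sN=\bigoplus_{g\ge0}C_*(G_{n_0+2g},\cS\otimes\psi)
\]
are a differential graded algebra and a right module over it, both $\mathfrak g$-equivariant. We call $g$ the \emph{grade}, and put $\sR=H_0(\sA)$. Note that $\sA$ depends only on $k_1,\dots,k_l$. We write $\mathrm B(\cdot,\sA,\cdot)$ for the two-sided normalised bar complex.

\begin{lemma}\label{cells}
The groups $H_d\mathrm B(\sN,\sA,\C)$ and $H_d\mathrm B(\C,\sA,\C)$ are finite-dimensional and lie in grades $g\le d$.
\end{lemma}

\begin{proof}
For a configuration of $n=n_0+2g$ points, let $\eta_1\le\dots\le\eta_n$ be the values of $\Re\sqrt t$ at the points, and put $\eta_0=0$. For $0\le i<g$ let $O_i$ be the open set where $\eta_{n_0+2i}<\eta_{n_0+2i+1}$. If $i_1<\dots<i_r$, then $O_{i_1}\cap\dots\cap O_{i_r}$ is aspherical, with fundamental group
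\[
G_{n_0+2i_1}\times B_{2(i_2-i_1)}\times\dots\times B_{2(g-i_r)}.
\]
By Mayer--Vietoris, the grade $g$ part of $\mathrm B(\sN,\sA,\C)$ computes the homology of $\Conf_n(U)$ relative to $\bigcup O_i$. The complement of $\bigcup O_i$ is closed and semialgebraic of codimension at least $g$. So the relative homology is finite-dimensional and vanishes below degree $g$. For the second complex use configurations in $\Re\sqrt t>0$ and the indices $1\le i<g$; the bar degree is then larger by one.
\end{proof}

Let $\Sigma=\cS(\mathbb H_1)^{\mathrm{SL}(\mathbb H_1)}$, which embeds in $\sR_1$. For $s\in T$ let $\rho_s\in\prod\mathrm{SL}(F_i)$ be the monodromy around $s$ along the vertical half-line above $s$. These elements generate the monodromy group of $\bigoplus\cF_i$.

\begin{lemma}\label{transport}
The space $\Sigma$ is central in $H_*(\sA)$. For each $s\in T$ there is $c_s\in\C^\times$ such that $(\sigma-c_s\rho_s\sigma)^{d+1}$ kills $H_d(\sN)$ for all $\sigma\in\Sigma$.
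\end{lemma}

\begin{proof}
Suppose that a group $G$ of braids moves a configuration, and add two points in a small disc that these braids avoid. Let $V_i^+$ be the new cohomology and $\delta$ the vanishing cycle of the pair. The subspace $\Lambda_i=\delta\otimes F_i$ is isotropic, and $\Lambda_i^\perp/\Lambda_i=V_i$ by representing classes by cycles that avoid the disc. This identification is flat as the disc moves. A compatible $G$-equivariant splitting $V_i^+=V_i\perp(\mathbb H_1\otimes F_i)$ gives a map
\begin{equation}\label{add}
\cdot\wedge\sigma:H_*(G,\cS)\to H_*(G\times B_2,\cS^+).
\end{equation}

We claim that \eqref{add} does not depend on the splitting. Grade $\cS^+=\cS\otimes\cS(\mathbb H_1)$ by a torus of $\mathrm{SL}(\mathbb H_1)$ for which $\delta$ has weight $1$. Two splittings differ by isometries acting trivially on $\Lambda_i$ and on $\Lambda_i^\perp/\Lambda_i$. These act as the identity plus an operator that raises weights. Since $\sigma$ has weight $0$, the two maps on coefficients differ by a $G$-map into $\cS\otimes\cS(\mathbb H_1)_{>0}$. The generator $\tau$ of $B_2$ acts as a transvection along $\delta$, so vectors of positive weight lie in the image of $\tau-1$. The difference is therefore $\tau-1$ composed with a $G$-map, and it vanishes in homology.

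It follows that we may carry the disc along any path that avoids the braids of $G$, transporting $\sigma$ in the local systems, without changing the resulting class. Carrying it from the left of $2g$ strands to their right proves centrality.

For the second assertion, filter $\Conf_n(U)$ by the open sets on which at most $j$ points lie on the vertical half-line above $s$. Adding a pair far to the right respects this filtration. By the Thom isomorphism, the first page of the spectral sequence consists, in total degree $d$, of $H_{d-j}$ of the strata with exactly $j$ points on the half-line, for $0\le j\le d$. Up to homotopy those $j$ points are fixed, and the others move in a large disc from which a neighbourhood of the half-line has been removed. Carry the new pair once around the boundary of this region. With a suitable orientation this changes $\sigma$ into $c_s\rho_s\sigma$, where $c_s$ comes from $\psi$. So $\sigma-c_s\rho_s\sigma$ kills the first page, and its $(d+1)$-st power kills $H_d(\sN)$.
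\end{proof}

Put $\sP=\Sym\Sigma$. The projective space $\operatorname{Proj}\sP$ contains the Lagrangian Grassmannian of $F\oplus F^*=\bigoplus F_i\otimes\C^{2k_i}$. Let $\mathbb O$ be the subvariety of Lagrangians of the form $\bigoplus F_i\otimes L_i$, and $\mathfrak I\subset\sP$ its ideal. Thus $\mathbb O$ is a product of maximal orthogonal Grassmannians, and each of its components is a flag variety of $\mathfrak g$.

\begin{lemma}\label{support}
The ring $\sR$ is a finite $\sP$-module, and each $H_d(\sN)$ is killed by a power of $\mathfrak I$.
\end{lemma}

\begin{proof}
The generators of $B_{2g}$ act on $\mathbb H_g$ by transvections along a chain $\delta_1,\dots,\delta_{2g-1}$. The chain spans $u^\perp$, where $u=\delta_1\pm\delta_3\pm\dots\pm\delta_{2g-1}$. In $\mathfrak{sp}(\mathbb H_g)=\Sym^2\mathbb H_g$ the elements $\delta_i^2$ generate $\Sym^2(u^\perp)$, because $[\delta_i\delta_j,\delta_{j+1}^2]$ is a non-zero multiple of $\delta_i\delta_{j+1}$ for $i\le j$. Hence $\sR_g$ is the space of coinvariants of the stabiliser of $u$.

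The torus of the previous proof acts diagonally on $\mathbb H_g=\mathbb H_1\perp\dots\perp\mathbb H_1$ and scales $u$. So it grades the ring $\sR$ by weight. The weights in $\sR_1$ are non-positive, and the part of weight zero is $\Sigma$. On $\sR_g$ the torus acts like a torus that scales $u$ inside a single hyperbolic plane, so all weights are at least $-2k$. Since $\sR$ is generated by $\sR_1$ and $\Sigma$ is central, $\sR$ is finite over $\sP$.

The image of $\sP$ is the part of weight zero. In grade $g$ this is the space of coinvariants of a parabolic subgroup, and hence of $\mathrm{Sp}(\mathbb H_g)$. By Howe duality the image of $\sP$ is thus the coordinate ring of the Lagrangian Grassmannian. By Lemma \ref{transport}, the zeros of the annihilator of $H_d(\sN)$ are Lagrangians fixed by every $\rho_s$. The $F_i$ are irreducible and distinct, so these Lagrangians lie in $\mathbb O$.
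\end{proof}

\subsection{The stable range}
The next lemma, an analogue of the stable vanishing in \cite{BDPW}, is the source of the uniformity in $U$.

\begin{lemma}\label{stable}
Fix $d$ and $\lambda$. If $H_d(G_n,V_\lambda\otimes\psi)\ne0$ for infinitely many $n\equiv n_0\pmod2$, then $\psi^2=1$ and $|\lambda|\le4d$.
\end{lemma}

\begin{proof}
Let $r$ be large, and put $m_i=|\lambda^i|+2r$, $m=\sum_{i\le l}m_i$ and $W=\bigotimes_{i\le l}V_i^{\otimes m_i}$. Implied constants in this proof are independent of $r$ and $n$. For large $n$ the multiplicity of $V_\lambda$ in $W$ is at least $\prod_i\binom{m_i}{2r}(2r-1)!!$, by Brauer's decomposition of tensor space. So for some arbitrarily large $n$,
\begin{equation}\label{lower}
\dim H_d(G_n,W\otimes\psi)\gg r^{|\lambda|}\big((2r-1)!!\big)^l.
\end{equation}

By the K\"unneth formula this group is $H_c^{2n+m-d}$ of $\Conf_n(U)\times\C^m$, with coefficients in $\psi$ times the exterior product of the sheaves $j_*(\cF_i\otimes\chi_D)$. Stratify $\C^m$ according to which coordinates of $y\in\C^m$ lie at which points of $T$, and which of the others coincide. Over $y$ we have a constant space tensored with the cohomology of $\Conf_n(U\setminus y)$ with coefficients in $\psi\chi_y$, where $\chi_y$ is the local system of $\sqrt{\prod(t-y_j)}$. If $\psi\chi_y$ is non-trivial, this vanishes above degree $3n/2$ by Lemma \ref{blocks}. Such strata contribute nothing once $n>2(m+d)$.

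For the other strata $\psi^2=1$, and the coordinates outside $T$ form $b$ clusters of even size. Put $d_1=m-2b$ and $d_2=d-d_1$. At most $2d_1$ coordinates lie outside clusters of size two. The stratum contributes the $S_n$-invariants in $H_c^{2(b+n)-d_2}$ of $\PConf_{b+n}(U)$, where each cluster carries the tensor product of its $\cF_i$, tensored with a space of dimension at most $2^d$. In a term of Lemma \ref{blocks}, all but at most $2d_2$ of the $b+n$ points are singletons carrying $H_c^2$. For a cluster of size two, $H_c^2(U,\cF_i\otimes\cF_j)$ has dimension $1$ if $i=j$ and vanishes otherwise.

So in a non-zero term all but $s\le4d$ of the $m$ coordinates are matched in pairs with the same index $i$. Given the matching there are $O(1)$ orbits of terms under $S_n$, and each term has dimension $O(1)$. Counting the matchings bounds the left side of \eqref{lower} by
\[
\ll\sum_{s\le4d}r^{s+(|\lambda|-s)/2}\big((2r-1)!!\big)^l.
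\]
Letting $r\to\infty$ gives $|\lambda|\le4d$.
\end{proof}

\subsection{Proof of Theorem \ref{vanishing}}
We measure defects in grade $g$ using the dimensions $N_i=N_i(n_0)+4g$. We first record a consequence of Bott's theorem. Let $M$ be a finite, graded, equivariant $\sP$-module killed by a power of $\mathfrak I$. The sheaf $\widetilde M$ is filtered by irreducible homogeneous bundles on the components of $\mathbb O$. At a torus-fixed point, $\mathcal O(1)$ has weight $2\eta$ with $\eta\in\{\pm1\}^k$. Let $\xi$ be an extreme weight of the fibre of one of the bundles there. The cohomology of its $g$-th twist has highest weight satisfying $\|\mu\|\ge2kg+\langle\eta,\xi\rangle-C$. For large $g$ its $H^0$ is non-zero, with $\|\mu\|=2kg+\langle\eta,\xi\rangle$. Therefore:
\begin{itemize}
\item[$(*)$] the largest defect in $M_g$ is a constant $e(M)$ for large $g$, and for all $g$ and $i$ the defects in $H^i(\widetilde M(g))$ are at most $e(M)+C$.
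\end{itemize}
We put $e(M)=-\infty$ if $\widetilde M=0$.

Let $\sF=\mathrm B(\sN,\sA,\sR)$. This is a complex of free $\sR$-modules, and its equivariant minimal model has terms $\sZ_d\otimes\sR$, where $\sZ_d=H_d\mathrm B(\sN,\sA,\C)$. By Lemmas \ref{cells} and \ref{support}, each $H_d(\sF)$ is finite over $\sP$. There is a spectral sequence $\operatorname{Tor}^{H_*(\sA)}(H_*(\sN),\sR)\Rightarrow H_*(\sF)$. As $\sP$ is central, it shows that $H_d(\sF)$ is killed by a power of $\mathfrak I$.

Write $H^i_+$ for local cohomology at the irrelevant ideal of $\sP$; we use it as in \cite{GLP}. The groups $H^i_+(\sR)$ vanish for $i>C$ and in grades above $C$. The hypercohomology $H_+^{-d}(\sF)$ is built from subquotients of $\sZ_{d+i}\otimes H^i_+(\sR)$. Hence
\begin{equation}\label{local}
H_+^{-d}(\sF)\text{ vanishes in grades }g>d+C.
\end{equation}
The same reasoning applies to $\mathrm B(\C,\sA,\sR)$. Its homology $\sZ'_r$ is killed by a power of the irrelevant ideal, and so equals its local hypercohomology. Thus $\sZ'_r$ lies in grades at most $r+C$. Its $\mathfrak g$-weights in grade $g$ have norm at most $2kg$. So tensoring with $\sZ'_r$ raises grades and defects by at most $4k(r+C)$.

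Filtering $\sN$ by its truncations gives a spectral sequence
\begin{equation}\label{ss}
E^2_{r,s}=H_r\mathrm B(H_s(\sN),\sA,\sR)\Longrightarrow H_{r+s}(\sF),\qquad E^2_{0,s}=H_s(\sN).
\end{equation}
We have $\mathrm B(H_s(\sN),\sA,\sR)=H_s(\sN)\otimes_\sR\mathrm B(\sR,\sA,\sR)$, and the last factor has a minimal model with terms $\sR\otimes\sZ'_r$. So $E^2_{r,s}$ is a subquotient of $H_s(\sN)\otimes\sZ'_r$. In particular:
\begin{itemize}
\item[$(**)$] every constituent of $H_d(\sN)$ occurs, in the same grade, in $H_d(\sF)$ or in $H_{d+1-r}(\sN)\otimes\sZ'_r$ for some $r\ge2$.
\end{itemize}

By $(*)$ each $H_d(\sF)$ has bounded defect. By $(**)$ and induction, so does each $H_d(\sN)$. Only finitely many $\lambda$ therefore contribute to it. Half twists act unipotently, so $\det V_i$ comes from one of the finitely many quadratic characters of $U$. Lemma \ref{stable} now shows that, in large grades, $H_d(\sN)$ has defect at most $4d$ and vanishes unless $\psi^2=1$. By \eqref{ss} we get $e(H_d(\sF))\le C(d+1)$, and $e(H_d(\sF))=-\infty$ if $\psi^2\ne1$.

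Next let $g>d+C$ and $M=H_d(\sF)$. The quotient $M_g/H^0_+(M)_g$ embeds in $H^0(\widetilde M(g))$. By \eqref{local} and the spectral sequence $H^i_+(H_s(\sF))\Rightarrow H_+^{i-s}(\sF)$, each constituent of $H^0_+(M)_g$ occurs in
\[
H^i_+\big(H_{d+i-1}(\sF)\big)_g=H^{i-1}\big(\widetilde{H_{d+i-1}(\sF)}(g)\big)
\]
for some $2\le i\le C$. So by $(*)$ there is $C_1=C_1(k)$ such that, in grades above $C_1(d+1)$, the module $H_d(\sF)$ has defect at most $C_1(d+1)$ and vanishes unless $\psi^2=1$. Enlarge $C_1$ so that $C_1(r-1)\ge4k(r+C)$ for all $r\ge2$. Then $(**)$ and induction on $d$ give the same statement for $H_d(\sN)$. \qed

\section{Proof of Theorem \ref{main}}\label{S5}

We start with the main term. Suppose that $|x_i|\le q^{1/5}$. At a prime $P\nmid Q\Delta$ of degree $d$, the Euler factor of $Z_I$ is
\[
1+\frac1{|P|}\Big(\sum_i\lambda_i(P^2)x_i^{2d}+\sum_{i<j}\lambda_i(P)\lambda_j(P)(x_ix_j)^d\Big)+O\big(|P|^{-6/5}\big),
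\]
and the remaining factors are $O(1)$. Writing $L$--functions in the variable $q^{-s}$, we get
\begin{equation}\label{factor}
Z_I(x)=\mathcal C_I(x)\prod_i\cL\Big(\Sym^2E_i,\frac{x_i^2}q\Big)\prod_{i<j}\cL\Big(E_i\otimes E_j,\frac{x_ix_j}q\Big),
\end{equation}
where $\mathcal C_I\ll C^\cc$ is an absolutely convergent Euler product. Apart from one zeta factor for each pair $i\sim j$, these $L$--functions are polynomials of degree $O(\cc)$ that satisfy the Riemann Hypothesis. Hence $Y_I$ is holomorphic and $O(C^\cc)$ in this region. Define $c_\X(\m)$ in the same way as $c_D(\m)$, and write $|\m|=\sum m_i$. Cauchy's estimate for $\Pi Z_I$ gives
\begin{equation}\label{tail}
\mathbb E\big(\epsilon_I(\X)c_\X(\m)\big)\ll C^\cc q^{C-|\m|/5}.
\end{equation}

Let $\m^I$ be obtained from $\m$ by changing $m_i$ to $N_i'-m_i$ for $i\in I$. We have $\Pi(x)=\Pi(x^I)\prod_{i\in I}x_i^{2k_i-2}$. So \eqref{fe} gives $c_D(\m^I)=\epsilon_I(D)c_D(\m)$, and
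\begin{equation}\label{expand}
\Pi(x)\cM(x)=\sum_I\sum_{\m\ge0}\mathbb E\big(\epsilon_I(\X)c_\X(\m)\big)x^{\m^I}
\end{equation}
in the region $\mathcal R$ where $10/11\le|x_i|\le11/10$. If $i\sim j$, the right side changes sign when $x_i$ and $x_j$ are exchanged. It is multiplied by $-(x_ix_j)^{-N_i'}$ under $(x_i,x_j)\mapsto(1/x_j,1/x_i)$. It therefore vanishes wherever $\Pi$ does, and $\cM$ is holomorphic on $\mathcal R$.

A bound for $\Pi H$ on $\mathcal R$, with $H$ holomorphic, implies the same bound for $H$ on the unit torus, up to a constant depending on $k$. To see this, restrict to the curve $(x_1e^z,x_2e^{2z},\dots,x_ke^{kz})$. Choose a circle $|z|=r\le1/(20k)$ on which $|\Pi|\gg1$, and apply the maximum principle. In particular $\cM\ll C^\cc q^C$ on the unit torus. So \eqref{mainsum} is trivial for $n\le4$, and we assume that $n\ge5$.

We next evaluate $\langle\chi_D(f)\rangle$. The sum of $\chi_D(f)$ over $X(\F_q)$ is the coefficient of $u^n$ in $\prod_{P\nmid Q\Delta}(1+(\frac Pf)u^{\deg P})$. This product is $1-qu^2$ times a Dirichlet $L$--function modulo $f$, up to Euler factors at the primes dividing $Q\Delta f$. Move the contour to $|u|=q^{-1/2}$ and use Weil's theorem. We cross a pole, at $u=1/q$, only if $f$ is a square. Applying this to the polynomials $Gf$ with $\deg f\ll\cc$, we find
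\begin{equation}\label{chars}
\langle\chi_D(f)\rangle=\mathfrak A\,\mathbb E\X(f)+O\big(C^\cc q^{h-n/2}\big),\qquad\mathfrak A=\frac{q^n-q^{n-1}}{|J(\F_q)|}\prod_{P\mid Q\Delta}\Big(1+\frac1{|P|}\Big)^{-1}.
\end{equation}
Note that $C^{-\cc}q^h\le\mathfrak A\le C^\cc q^h$.

Write $\mathcal E=C^\cc q^{C+(1-c)h}$. Each $c_D(\m)$ is a bounded linear combination of trace functions of the sheaves $\cS_{\m'}$. So Proposition \ref{prop} gives
\[
\sum_{D\in\cA^*}c_D(\m)=\langle c_D(\m)\rangle+O(\mathcal E).
\]
If $\dist(\m)>n/2$, this is $O(\mathcal E)$ by Proposition \ref{twisted}(b). Since $N_i'>n$, every other index is uniquely of the form $\m^I$ with $|\m|\le n/2$. By \eqref{series}, $\epsilon_I(D)c_D(\m)$ is then a linear combination of values $\chi_D(f)$ with $\deg f\ll\cc$, whose coefficients have total size $O(C^nq^{n/4})$. Thus \eqref{chars} gives
\[
\sum_{D\in\cA^*}c_D(\m^I)=\mathfrak A\,\mathbb E\big(\epsilon_I(\X)c_\X(\m)\big)+O(\mathcal E).
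\]
Sum over the indices and complete the sum using \eqref{tail}. By \eqref{expand},
\[
\Pi(x)\Big(\sum_{D\in\cA^*}\prod_i\cL_i(x_i,D)-\mathfrak A\,\cM(x)\Big)\ll\mathcal E\qquad(x\in\mathcal R).
\]
We remove $\Pi$ as explained above. Proposition \ref{prop} with $\m=0$ and \eqref{chars} show that $|\cA^*|=\mathfrak A+O(\mathcal E)$, and \eqref{mainsum} follows.

Finally, under \eqref{range} we may assume that $C^{2\cc}q^C\le q^{ch/2}$. Then $|\cA^*|\ge\mathfrak A/2$, and dividing by $|\cA^*|$ gives the second assertion. \qed

\section{Proof of Theorem \ref{leading}}

In this section and the next, implied constants may depend on $k$, $\varepsilon$ and $q$. Write $Y=Y_\emptyset$ and $\mathbf 1=(1,\dots,1)$, and let $|x_i|\le q^{1/5}$. The Euler factors of $Z_\emptyset$ are $1+O_k(|P|^{-3/10})$, so they do not vanish for large $q$. The primes dividing $Q\Delta$ contribute $O(\cc^{7/10})$ to $\log\mathcal C_\emptyset$. By its Euler product and the Riemann Hypothesis, each polynomial $L$--function in \eqref{factor} has logarithm
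\[
\ll\sum_{r\ge1}\min(q^r,\cc q^{r/2})\,q^{-3r/5}\ll\cc^{4/5}.
\]
Thus $\log Y\ll\cc^{4/5}$ and $Y(\mathbf 1)>0$.

The quotient $Y_I/Y$ is, up to sign, a product of local ratios $\theta_P(x)$ over certain primes $P\mid\Delta$ with $P\nmid Q$. Here $\theta_P$ is the mean of $\X(P)$ weighted by the local factor of $\prod_i\cL_i$, and $|\theta_P|\le1/3$ for large $q$. Cauchy's estimate now gives
\begin{equation}\label{flat}
Y_I(x)=Y_I(\mathbf 1)+O\big(Y(\mathbf 1)\cc^{-1/5}\big)\qquad\text{when }|x_i-1|\ll1/\cc.
\end{equation}
Moreover $\mathfrak a/Y(\mathbf 1)$ is $2^l$ times the probability that all $\epsilon_i(\X)=1$, when the signs $\X(P)$ at these primes are given the means $\theta_P(\mathbf 1)$. Since $\cA$ is not obstructed, this event is a solvable system of $l$ linear equations modulo $2$. It determines at most $l$ of the signs in terms of the others, so its probability is at least $3^{-l}$. Hence $\mathfrak a\asymp Y(\mathbf 1)$.

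We may suppose that $\cc$ is large. Put $x_i=e^{-z_i/N_i}$, so that $\cM(\mathbf 1)$ is the mean of $\cM$ over the torus $|z_i|=i$. Since $N_i\asymp\cc$, \eqref{flat} shows that on this torus
\[
\cM(x)\prod_{i\le l}N_i^{-k_i(k_i-1)/2}=\sum_IY_I(\mathbf 1)\frac{\exp(-\sum_{i\in I}z_i)}{\prod_{i<j,\ i\sim j}(z_i^I+z_j^I)}+O\big(\mathfrak a\cc^{-1/5}\big),
\]
where $z^I$ has the coordinates in $I$ negated. The value $Y_I(\mathbf 1)$ depends only on the parity of the intersection of $I$ with each class of equal curves.

For a class of size $r$, consider $\sum_I\prod_{i\in I}x_i^N\prod_{i<j}(1-x_i^Ix_j^I)^{-1}$, summed over its subsets of a given parity. By Weyl's formula this is a monomial times the character of the $\mathfrak{so}_{2r}$-module with highest weight $(N/2,\dots,N/2,\pm N/2)$. That module has dimension $\prod_{0\le i<j<r}(N+i+j)/(i+j)$. Letting $N\to\infty$, the corresponding sum in the variables $z$ has mean $\gamma_r$ for either parity. Therefore
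\[
\cM(\mathbf 1)=\big(1+O(\cc^{-1/5})\big)\,\mathfrak a\prod_{i\le l}\gamma_{k_i}N_i^{k_i(k_i-1)/2}.
\]
The error term in Theorem \ref{main} is exponentially small in $\cc$, so it is absorbed. \qed

\section{Proof of Corollary \ref{cor}}

Put $L(D)=\prod_{i\le k}L(E_i\otimes\chi_D,\frac12)$. Apply Theorem \ref{leading} to $E_1,\dots,E_k$, and to the same list with every curve repeated twice. The means of $L(D)$ and $L(D)^2$ over $\cA^*$ are both $\exp(O(\cc^{4/5}))$. By the Cauchy--Schwarz inequality,
\[
\#\{D\in\cA^*:L(D)\ne0\}\ge\frac{\big(\sum_{D\in\cA^*}L(D)\big)^2}{\sum_{D\in\cA^*}L(D)^2}\ge|\cA^*|\exp\big(-O(\cc^{4/5})\big).
\]
Finally $\cc\ll h$, and \eqref{chars} gives $|\cA^*|\ge\mathfrak A/2\gg q^h/\log\cc$. \qed

\end{document}
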